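\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\Af}{\mathbb A_f}
\newcommand{\HH}{\mathbb H}\newcommand{\TT}{\mathbb T}\newcommand{\x}{\mathbf x}
\newcommand{\q}{\mathfrak q}\newcommand{\p}{\mathfrak p}\newcommand{\m}{\mathfrak m}
\newcommand{\cB}{\mathcal B}\newcommand{\cH}{\mathcal H}\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\red}{red}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SL}{SL}
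\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Ver}{Ver}
\newtheorem{thm}{Theorem}\newtheorem{pro}{Proposition}\newtheorem{lem}{Lemma}

\title[Bianchi groups and the Bloch--Kato conjecture]{On the cohomology of Bianchi groups and the Bloch--Kato conjecture for non-critical adjoint $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/\Q$ be an elliptic curve without complex multiplication and $F$ an imaginary quadratic field of discriminant prime to its conductor. The value at $s=1$ of the adjoint $L$-function of $E$ over $F$ is not critical. We prove the $p$-part of the Tamagawa number conjecture for this value, with respect to the line of motivic cohomology spanned by a Beilinson--Flach class, for all $p$ in an explicit set of density one among the primes split in $F$. We deduce the conjecture for the twist of the adjoint motive by the odd character of $F$. The main step identifies the index of the Beilinson--Flach class with the order of the adjoint Selmer group, by computing both with derived Hecke operators.
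\end{abstract}
\maketitle

\section{Introduction}

Definitions omitted here will be found in Section \ref{not}.

Let $F\subset\C$ be an imaginary quadratic field, with discriminant $-D$, class number $h_F$ and character $\chi$. Let $E/\Q$ be an elliptic curve without complex multiplication, of conductor $N$ prime to $D$. Let $\omega$ be a N\'eron differential and $\Omega=\frac i2\int_{E(\C)}\omega\wedge\bar\omega$. The adjoint motive $A=\mathrm{Sym}^2h^1(E)(1)$ satisfies
$$L(A/F,s)=L(A,s)\,L(A\otimes\chi,s).$$
At $s=1$ the first factor is critical, and its Bloch--Kato conjecture \cite{BK} follows from Wiles' method \cite{DFG}. The second factor is not critical, which reflects the defect $\ell_0=1$ of $\PGL_2$ over $F$. Beilinson \cite{Be} showed that it is given by the regulator of a motivic class, up to a rational factor. We determine the $p$-part of this factor.

For a prime $p$, let $T=\End^0(T_pE)$ be the lattice of endomorphisms of trace zero, $V=T\otimes\Q_p$ and $W=V/T$. We consider the following assumptions.

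\medskip
$(Surj)$ $p\ge7$, $p\nmid NDh_F$, and $G_\Q\to\mathrm{Aut}\,E[p]$ is surjective.

\smallskip
$(Loc)$ For every place $v\mid ND$ of $F$, $p\nmid(\Nm v)^2-1$ and $H^0(F_v,(T/p)(1))=0$.

\smallskip
$(Ord)$ $p$ splits in $F$ and $a_p(E)\not\equiv0,\pm1\pmod p$.
\medskip

We call $p$ \emph{admissible} if all three hold. By Serre's theorems, the first two exclude finitely many primes and the last excludes a set of split primes of density zero. Fix $\overline\Q\subset\overline\Q_p$ and write $a\sim b$ if $a/b$ is algebraic and a $p$-adic unit. We denote by $\Sel$ the Bloch--Kato Selmer groups, and by $\Reg$ and $r_p$ the real and $p$-adic regulators.

\begin{thm}\label{main}
There is a Beilinson--Flach class $\xi\in H^1_{\mathcal M}(F,A(1))$, anti-invariant under $\Gal(F/\Q)$ and with $\Reg\xi\ne0$, which has the following properties for every admissible $p$.

(1) $\Sel(F,W)$ is finite, $H^1_f(F,T(1))$ is free of rank one, and $r_p(\xi)$ is a basis of $H^1_f(F,V(1))$.

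(2) Define $\ind_p\xi\in p^\Z$ by $\Z_p\,r_p(\xi)=\ind_p\xi\cdot H^1_f(F,T(1))$. Then
$$\frac{L(A/F,1)}{\pi\,\Omega^2\Reg\xi}\sim\frac{\#\Sel(F,W)}{\ind_p\xi},\qquad
\frac{L(A\otimes\chi,1)}{\Omega\Reg\xi}\sim\frac{\#\Sel(\Q,W\otimes\chi)}{\ind_p\xi}.$$
\end{thm}

These formulas are the $p$-parts of the Tamagawa number conjecture for $A(1)$ over $F$ and for $A\otimes\chi(1)$ over $\Q$ (Section \ref{tam}). As is usual at non-critical points, the line $\Q\xi$ takes the place of the integral motivic cohomology. That group is conjectured to have rank one, and we do not prove this.

Tilouine and Urban proved the Bloch--Kato conjecture for even quadratic twists of $A$ in \cite{TU1}. They left the odd case as a conjecture, and reformulated it as a formula for the Bianchi period of degree two. In \cite{TU2} they set up the conjecture for adjoint motives over CM fields; part (1) above is the surjectivity of $r_p$ asked for there. At non-critical points the conjecture is known for Dirichlet characters and in CM cases (see for instance \cite{Ki}). We know of no earlier case for the symmetric square of a non-CM curve. Finiteness of adjoint Selmer groups over CM fields is known in many cases \cite{AC,AHTW}, and there are related results on derived deformation rings in characteristic zero \cite{Mo}. These do not give the order of the Selmer group. The Euler system of \cite{LZ} gives upper bounds for suitable twists.

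Theorem \ref{main} follows from three results on the Bianchi threefold $Y$ of level $N$. Let $\Pi$ be the base change of $E$ to $F$ and $\x\in H^1(Y,\Z)$ a primitive class belonging to $\Pi$. Let $\langle\x,\x\rangle$ be the square of its harmonic norm. For a split prime $\q$ of norm $q$, the derived Hecke operator of Venkatesh \cite{Ve} gives an element $b_\q(\x,\x)\in\F_q^\times\otimes\Z_p$.

\begin{thm}\label{rec}
There is an anti-invariant Beilinson--Flach class $\xi$ such that $\Reg\xi=\pm\langle\x,\x\rangle$ and such that, for $p\nmid6N$, we have $r_p(\xi)\in H^1_f(F,V(1))$ and $\red_\q r_p(\xi)=\pm b_\q(\x,\x)$ up to torsion bounded independently of $\q$.
\end{thm}

Up to rational factors, these two identities are predicted in \cite{PV} and \cite{Ve}. For our purpose it is essential that they hold for the same class with no undetermined factor. From now on $\xi$ is this class.

\begin{thm}\label{index}
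For admissible $p$, part (1) of Theorem \ref{main} holds and $\ind_p\xi=\#\Sel(F,W)$.
\end{thm}

\begin{thm}\label{per}
For admissible $p$, we have $\langle\x,\x\rangle\sim L(A/F,1)/\pi\Omega^2$.
\end{thm}

To prove Theorem \ref{rec} we represent $\x$ by totally geodesic surfaces, as in \cite{Hi,BSV}. Two such surfaces meet along closed geodesics, whose lengths and holonomies are given by units of real quadratic fields. Kronecker's solution of Pell's equation expresses the same units by CM values of a modular unit. The comparison of the resulting sums is modelled on \cite{HZ} and \cite{Za}. Elliptic units play a similar role in the weight one theorem of \cite{DHRV}.

Theorem \ref{index} uses the patching method of Calegari and Geraghty \cite{CG} and the Koszul description of cohomology that underlies \cite{GV,TU2}. The minors that occur are close to the congruence ideals of \cite{IKMU}. Patching requires local-global compatibility without a nilpotent ideal, which is a hypothesis in \cite{TU1,TU2}. We prove what we need by the method of \cite{ACC}. This is the only use of $(Ord)$ in Theorem \ref{index}: at inert or supersingular primes that theorem is conditional on Proposition \ref{lgc}.

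Theorem \ref{per} amounts to an integral period relation. It was proved in \cite{TU1} when, among other hypotheses, an odd number of primes dividing $N$ are inert in $F$. We remove the parity condition by using Kurihara numbers.

\section{Notations and known results}\label{not}

\subsection{Motivic classes}
We write $H^1_{\mathcal M}(F,A(1))$ for the direct factor of $CH^2(E_F\times E_F,1)\otimes\Q$ cut out by $\mathrm{Sym}^2h^1(E)$. Let $X$ be a smooth projective curve over $F$, not necessarily geometrically connected, and $u$ an invertible rational function on it. If $\alpha,\beta\colon X\to E_F$ send the zeros and poles of $u$ to $0$, then $(\alpha,\beta)_*(X,u)$ is a higher Chow cycle. Let $\xi(\alpha,\beta,u)$ be its projection to $H^1_{\mathcal M}(F,A(1))$. A Beilinson--Flach class is a linear combination of these, with $X$ a modular curve and $u$ a modular unit.

The real regulator takes values in $\R J$, where $J\in\End^0H_1(E(\C),\R)$ is the complex structure. Up to a fixed signed power of $2$, its coordinate is
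\begin{equation}\label{reg}
\Reg\xi(\alpha,\beta,u)=\Omega^{-1}\,\mathrm{Re}\int_{X(\C)}\log|u|\;\alpha^*\omega\wedge\overline{\beta^*\omega}.
\end{equation}

The letter $\q$ denotes a prime of $F$ above a split prime $q\nmid Np$. Let $\Fr$ and $\Ver$ be the Frobenius and Verschiebung of $E$ modulo $\q$. The trace pairing with $\Fr-\Ver\in T$ gives
$$\red_\q\colon H^1_f(F,T(1))\to H^1(\F_q,T(1))\to H^1(\F_q,\Z_p(1))=\F_q^\times\otimes\Z_p.$$
Let $\cP$ be the Poincar\'e bundle on $E\times E$, rigidified along the axes. The \'etale cycle map commutes with products and push-forwards. Hence, for almost all $\q$ and with a fixed sign,
\begin{equation}\label{red}
\red_\q r_p\xi(\alpha,\beta,u)=u(\mathrm{div}\,\sigma)^{\pm1}.
\end{equation}
Here $\sigma$ is a rational section of $((\Fr-\Ver)\alpha,\beta)^*\cP$ on $X_{\F_q}$ that agrees with the rigidification at the zeros and poles of $u$.

We regard $\red=(\red_\q)_\q$ as a linear map from $H^1_f(F,V(1))$ to
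$$\mathcal U_p=\Big(\prod_\q\F_q^\times\otimes\Z_p\Big)\otimes\Q.$$
A family vanishes in $\mathcal U_p$ exactly when its members have bounded order. In particular, finitely many $\q$ may be ignored.

\subsection{Derived Hecke operators}
Let $G=\PGL_{2/\Q}$ and $G'=\mathrm{Res}_{F/\Q}\PGL_2$. Put $Y(U')=G'(\Q)\backslash\HH^3\times G'(\Af)/U'$, where $\HH^3$ has curvature $-1$, and $Y=Y(U_0(N))$. The stabilizers have order prime to $p$ if $p\ge5$. Rationally, the $\Pi$-parts of $H^1_c$ and $H^1$ coincide, and at level $U_0(N)$ they form the line $\Q\x$. We write $\langle\ ,\ \rangle$ for the $L^2$-product of harmonic representatives.

Adding Iwahori level at $\q$ gives a space with two projections $p_1,p_2$ to $Y(U')$. The character $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto a/d$ defines the Shimura class $\mathfrak S_\q$ in its $H^1$ with coefficients in $\F_q^\times\otimes\Z_p$. For $z_1,z_2\in H^1_c(Y(U'),\Z_p)$ put
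$$b_\q(z_1,z_2)=\int p_1^*z_1\cup p_2^*z_2\cup\mathfrak S_\q.$$
Then $b=(b_\q)_\q$ is a bilinear form with values in $\mathcal U_p$. The last assertion of Theorem \ref{rec} means that $\red r_p(\xi)=\pm b(\x,\x)$ in $\mathcal U_p$.

\section{Geodesic surfaces and modular units}

\subsection{The surfaces}
Choose primes $\ell,\ell'\nmid6N$, inert in $F$, with $a_\ell a_{\ell'}\neq0$. Let $\cB$ be the quaternion algebra of discriminant $\ell\ell'$, with main involution $\iota$, and let $H=\cB^\times/\Q^\times$. An isomorphism $\cB\otimes F=M_2(F)$ embeds $H$ in $G'$. Write $g\mapsto\bar g$ for the conjugation fixing $\cB$, and put
$$s(g)=\bar g^\iota g,\qquad\tau(g)=(\tr s(g))^2/\det s(g).$$
For $\gamma\in G$ put $\tau(\gamma)=(\tr\gamma)^2/\det\gamma$. An element is \emph{regular} if $\tau\ne0,4$. We then set
$$\delta=1-4/\tau,\qquad e=\tau/4-1,\qquad K_\tau=\Q(\sqrt\delta),\qquad K'_\tau=\Q(\sqrt{-D\delta}),$$
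and similarly over $\Q_v$. The quadratic algebra $K'_\tau$ has character $\eta'$ and discriminant $d'$.

\begin{lem}\label{orb}
Over $k=\Q$ or $\Q_v$, the invariant $\tau$ identifies the regular double cosets in $H(k)\backslash G'(k)/H(k)$ with the $\tau\neq0,4$ such that $\tau$ is a norm from $F\otimes k$ and $K'_\tau$ embeds in $\cB\otimes k$. The stabilizer $Z'_\tau=H\cap g^{-1}Hg$ is the torus $K'^\times_\tau/k^\times$.
\end{lem}
\begin{proof}
The element $s(g)$ is fixed by the unitary involution $g\mapsto\bar g^\iota$, its determinant is a norm, and $s(hgh')=\Nm(hh')\,h'^{-1}s(g)h'$. By Hilbert 90, the line through $s(g)$ determines $H(k)g$. The point of trace one on this line is $\frac12+\sqrt{-D}\,b$, where $b\in\cB\otimes k$ has trace zero and $b^2=-\delta/4D$. By Skolem--Noether, $\tau$ determines $b$ up to conjugacy. Conversely, a fixed element whose determinant is a norm is proportional to some $s(g)$, because binary hermitian forms with the same discriminant are similar.
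\end{proof}

In particular, a rational $\tau$ that occurs at all finite places is positive and occurs over $\Q$.

The group $H(\R)$ stabilizes a plane $P\subset\HH^3$ and acts on its coorientations by $\chi_\infty\circ\Nm$. Let $\phi$ be a smooth function on $G'(\Af)$, compactly supported modulo $H(\Af)$, with $\phi(hg)=\chi(\Nm h)\phi(g)$. The planes $P\times\{g\}$, weighted by $\phi(g)$, form a compact cooriented cycle $\Sigma(\phi)$ in $Y(U')$ for small $U'$, hence a class in $H^1_c$. For almost all $v$, let $\phi_v^\circ$ be the equivariant function supported on $H(\Q_v)G'(\Z_v)$ and equal to $1$ on $G'(\Z_v)$.

\begin{lem}\label{test}
There are a finite set $S$ containing the primes dividing $2\ell\ell'ND$, and integer-valued $\phi_i=\otimes_v\phi_{i,v}$ for $i=1,2$, such that:

(a) $\phi_{i,v}=\phi^\circ_v$ for $v\notin S$;

(b) for $v\in S$ and $g_i\in\mathrm{supp}\,\phi_{i,v}$, the element $g_2g_1^{-1}$ is regular, and for $v=\ell$ its algebra $K_\tau$ is a ramified field;

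(c) the $\Pi$-components $z_i$ of $\Sigma_i=\Sigma(\phi_i)$ satisfy $\langle z_1,z_2\rangle\ne0$.
\end{lem}
\begin{proof}
Let $\nu$ be a Hecke character of $F$ extending $\chi$. The Asai $L$-function of $\Pi\otimes\nu$ is $\zeta(s)L(A\otimes\chi,s)$. It has a pole at $s=1$, so $\Pi\otimes\nu$ is distinguished by $\GL_{2/\Q}$ \cite{Fli}. By \cite{FH} it is then distinguished by $\cB^\times$, unless its component at $\ell$ or $\ell'$ is induced from two characters trivial on the base field. That would force $a_\ell a_{\ell'}=0$. Thus the $(H,\chi\circ\Nm)$-period is nonzero on $\Pi$.

The minimal $K$-type generates $\Pi_\infty$. So some harmonic $1$-form belonging to $\Pi$ has a nonzero twisted average over $H(\Q)\backslash H(\mathbb A)$. This average is a coclosed $H(\R)^\circ$-invariant form on $\HH^3$. It is therefore a multiple of $d\rho/\cosh^2\rho$, where $\rho$ is the signed distance to $P$, and its flux through $P$ is nonzero. Hence the equivariant map sending $\phi$ to the $\Pi$-component of $\Sigma(\phi)$ is nonzero.

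By local multiplicity one \cite{Ha1,FH}, this map is a tensor product of local maps, and we obtain (a) for $S$ large. The pull-back of $\langle\ ,\ \rangle$ is a product of nonzero positive local forms, each given by a spherical character. By positivity, this distribution is nonzero in every neighbourhood of $1$. Near $1$ it is a combination of Fourier transforms of nilpotent orbital integrals on $\mathrm{Lie}\,H$ (Harish-Chandra for split $v$, and \cite{Ha2,RR} otherwise). So it is a locally integrable function there, and it is constant if $v=\ell$. We take $\phi_{1,v}$ supported near $H(\Q_v)$ and $\phi_{2,v}$ near $H(\Q_v)g$, for a suitable regular $g$ close to $1$.
\end{proof}

Fix a neat $U'\subset U_0(N)$, maximal outside $S$ and fixing the $\phi_i$, and give it volume $1$. Outside $S$, maximal compact subgroups of $G$, $G'$, $H$ have volume $1$. On tori, the image of the local units has volume $1$. Let $\cH$ be the ring generated by the $T_{\mathfrak l}$ for split $\mathfrak l$ outside $S$. For $h\in\cH$ and $\tau=\tau(g)$ regular, put $O'(\tau,h)=\prod_{v<\infty}O'_v(\tau)$, where
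$$O'_v(\tau)=\chi_v(\tr s(g))\,|\delta/d'|_v^{1/2}L_v(1,\eta')\int_{Z'_\tau(\Q_v)\backslash G'(\Q_v)}\phi_{1,v}(y)\,(h\phi_2)_v(gy)\,dy.$$
We set $O'_v(\tau)=0$ if $\tau$ does not occur. Here and below, $h$ is first taken to be a monomial, and Euler products at $1$ stand for $L$-values.

\begin{lem}\label{flux}
Let $\psi\in C_c^\infty(\R)$ be even. Sum the forms $\psi(w)\,dw$, where $w=\sinh\rho$, over the weighted planes of $h\Sigma_2$. The flux of the resulting form through $\Sigma_1$ is
$$\sum_\tau O'(\tau,h)\int_{w^2>e}\psi(w)\,dw.$$
The surfaces $\Sigma_1$ and $h\Sigma_2$ meet transversally along closed geodesics $C$, with invariants $0<\tau<4$. Let $n(C)$ be the product of the two weights and of $\sgn\tr s(g)$. Then
\begin{equation}\label{length}
\sum_{C\text{ of invariant }\tau}n(C)\,\mathrm{length}(C)=|\delta|^{1/2}O'(\tau,h).
\end{equation}
\end{lem}
\begin{proof}
Pairs of planes are classified by the double cosets of Lemma \ref{orb}, and only regular ones occur. Realize $\HH^3$ in the Minkowski space of real points fixed by $g\mapsto\bar g^\iota$, with the form $\det$. The unit normals of $P$ and $g^{-1}P$ are $n_1=1$ and $n_2=s(g)/\sqrt{\det s(g)}$. The function $w=(\,\cdot\,,n_2)$ has constant normal derivative $(n_1,n_2)=\chi_\infty(\tr s(g))\sqrt\tau/2$ along $P$. The projection of $n_2$ to $n_1^\perp$ has norm $-e$.

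If $e<0$, the planes meet along the axis of $Z'_\tau$, and $\int_P\psi(w)$ equals $|e|^{-1/2}\int_\R\psi$ per unit length of the axis. If $e>0$, it equals $\pi e^{-1/2}\int_{w^2>e}\psi$. By the class number formula, the adelic quotient of $Z'_\tau$ contributes the total length $\sqrt{d'}L(1,\eta')$ in the first case and the mass $\sqrt{|d'|}L(1,\eta')/\pi$ in the second. Since $\frac12\sqrt\tau\,|e|^{-1/2}=|\delta|^{-1/2}$, both assertions follow from the product formula.
\end{proof}

\subsection{The modular unit}
Let $U\subset G(\Af)$ be neat, maximal outside $S$, of volume $1$, and contained in $U_0(\ell)\cap\ker(\chi\circ\det)$. Let $X/\Q$ be the compactification of $X^\circ=G(\Q)\backslash(\C-\R)\times G(\Af)/U$. The locally constant function $\epsilon(z,g)=\sgn(\im z)\chi(\det g)$ is defined over $F$ and anti-invariant. Put
$$u=u_0^{\,\epsilon},\qquad u_0=\ell^{-6}\Delta(z)/\Delta(\ell z).$$
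Then $u$ is a unit on $X^\circ_F$, and the nontrivial element of $\Gal(F/\Q)$ inverts it.

Let $B\subset G$ be the upper triangular subgroup, and let $f^\circ_{v,s}$ be the spherical function equal to $|a/d|_v^s$ on $B(\Q_v)$. Let $f_s=\otimes f_{v,s}$, where $f_{v,s}=f_{v,s}^\circ$ for $v\neq\ell$ and $f_{\ell,s}(g)=f^\circ_{\ell,s}(g)-f^\circ_{\ell,s}(g\,\mathrm{diag}(\ell^{-1},1))$. Kronecker's limit formula gives
\begin{equation}\label{klf}
\log|u(z,g)|=-2\pi\Big[\sum_{\gamma\in B(\Q)\backslash G(\Q)}\sgn(\im\gamma z)\,|\im\gamma z|^s\chi(\det\gamma g)f_s(\gamma g)\Big]_{s=1}.
\end{equation}
Let $\gamma_\tau=\left(\begin{smallmatrix}1&-1/\tau\\1&0\end{smallmatrix}\right)$, with centralizer $Z_\tau$. The ring $\cH$ acts on the side of $G$ through $T_{\mathfrak l}\mapsto T_l$. For $\varphi=\varphi_S\otimes1_{G(\widehat\Z^S)}\in C_c^\infty(G(\Af))$, put
$$O(\tau,h)=-2\pi\Big[\int_{G(\Af)}(h\varphi)(g^{-1}\gamma_\tau g)\chi(\det g)f_s(g)\,dg\Big]_{s=1}=-2\pi\prod_vO_v(\tau).$$
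At almost all $v$ the local integral is $L_v(s,\chi)L_v(s,\eta')/\zeta_v(2s)$.

\begin{pro}\label{match}
There is a $\Q$-valued $\varphi$, supported at $\ell$ on regular elements with $K_\tau$ ramified, such that $O(\tau,h)=O'(\tau,h)$ for all $h\in\cH$ and all rational $\tau\ne0,4$.
\end{pro}
\begin{proof}
We first show that
\begin{equation}\label{fl}
O_v(\tau)=(1+\chi(v)v^{-1})\,O'_v(\tau)\qquad(v\notin S).
\end{equation}
Let $Z$ be the centralizer of $\gamma=\left(\begin{smallmatrix}t&-m\\1&0\end{smallmatrix}\right)$ in $\GL_2$ modulo scalars, and let $\Q_v[\gamma]$ have character $\eta$ and discriminant $d$. The function $f^\circ_{v,1}$ is a density on $\mathbb P^1(\Q_v)$, so its integral over $Z(\Q_v)g$ does not depend on $g$. For $g=1$ it is the Tate integral of the lattice $\Z_v+\Z_v\gamma$, divided by $\zeta_v(2)$. Thus
\begin{equation}\label{tate}
\int_{Z(\Q_v)}f^\circ_{v,1}(zg)\,dz=(1+v^{-1})L_v(1,\eta)\,|(t^2-4m)/d|_v^{1/2}.
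\end{equation}
If $v$ splits, the integral in $O'_v$ is the ordinary orbital integral of $h_v$, and \eqref{fl} follows.

Let $v$ be inert. Both sides vanish unless $\ord_v\tau=2k$ with $k\ge0$. Put $\kappa=v^{2k}\delta/4$ and
$$M^\pm(\kappa)=\sum_{n\ge0}(\pm1)^n\vol\{b\in\Z_v:\ v^n\mid b^2-\kappa\}.$$
The Iwasawa decomposition gives $O_v(\tau)=(-v)^kM^-(\kappa)$.

The vertices of the tree of $F_v$ fixed by conjugation are those of the tree of $\Q_v$. Hence $g\in\mathrm{supp}\,\phi_v^\circ$ if and only if $s(g)\in\Q_v^\times\GL_2(\cO_{F_v})$, and then $\phi^\circ_v(g)=(-1)^k\chi_v(\tr s(g))$. Up to this sign, the integral in $O'_v$ is therefore the orbital integral of $1_{M_2(\Z_v)}$ at a matrix of trace zero and square $-\kappa/D$. Applying \eqref{tate} to that matrix gives
$$O'_v(\tau)=(-v)^k(1+v^{-1})^{-1}M^+(-\kappa/D).$$
Let $a=\ord_v\kappa$, and let $c=2$ if $\kappa$ is a square and $c=0$ otherwise. The $n$-th volume in $M^\pm(\kappa)$ is $v^{-\lceil n/2\rceil}$ for $n\le a$, and $c\,v^{a/2-n}$ for $n>a$. As $-D$ is a nonsquare unit, summation yields
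$$M^-(\kappa)=\frac{v-1}{v+1}M^+(-\kappa/D)=\begin{cases}1-c\,v^{-a/2}/(v+1)&a\text{ even},\\1-v^{-(a+1)/2}&a\text{ odd}.\end{cases}$$
This proves \eqref{fl}.

Now let $v\in S$. By Lemma \ref{test}(b), $|D|_v^{1/2}O'_v$ is a rational, locally constant, compactly supported function on $\Q_v-\{0,4\}$. Fix $\tau$ in its support. The right translates of $f_{v,1}$ span all smooth densities on $\mathbb P^1(\Q_v)$ if $v\ne\ell$, and all those of mass zero if $v=\ell$. In the latter case $\chi\circ\det$ is nontrivial on $Z_\tau(\Q_\ell)$. So in all cases $g\mapsto\int_{Z_\tau}\chi(\det z)f_{v,1}(zg)\,dz$ is not identically zero. Hence some rational $\varphi_v$ with regular support has $O_v(\tau)\ne0$. The function $O_v$ is rational and locally constant, and $\varphi_v$ may be multiplied by any locally constant function of $\tau$. A partition of unity then gives $\varphi_v$ with $O_v=|D|_v^{1/2}O'_v$.

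With these choices $O=-2\pi D^{-1/2}L^S(1,\chi)\zeta^S(2)^{-1}O'$. The constant is rational, and we divide $\varphi$ by it.
\end{proof}

We shrink $U$ so that $\varphi$ is bi-invariant, keeping the measure $\varphi\,dg$ fixed. After scaling $\phi_1$ we may assume that $\varphi$ takes integer values.

\section{The reciprocity law}

\subsection{The motivic class}
Choose $h_0\in\cH$ acting on $\Pi$ by a nonzero scalar and killing all other generalized eigenspaces of $\cH$ in $H^1_c(Y(U'),\C)$, in $H^0(X,\Omega^1)$ and in the cuspidal divisors of $X$. Only the $\Pi$-part survives in the first space \cite{Ra}. Only the parts belonging to $E$ and its twist $E^\chi$ survive in the second, and nothing survives in the third. From now on $h=h_0^2$.

Let $\Gamma$ be the divisor on $X\times X$ defined by $h\varphi$. Both $\Gamma$ and its transpose kill cuspidal divisors. Since $\varphi_\ell$ has elliptic support, $\Gamma$ fixes no cusp.

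On the Jacobian, a multiple of $\Gamma$ is a sum of maps factoring through $E$ or $E^\chi$. By the Manin--Drinfeld theorem and the seesaw principle, there are $n\geq1$ and maps $\alpha_i,\beta_i\colon X_F\to E_F$ sending all cusps to $0$, such that
\begin{equation}\label{seesaw}
\cO(n\Gamma)\cong\bigotimes_i(\alpha_i\times\beta_i)^*\cP.
\end{equation}
For each $i$, the maps $\alpha_i,\beta_i$ are both invariant or both anti-invariant under $\Gal(F/\Q)$. Hence $\xi_0=\frac1n\sum_i\xi(\alpha_i,\beta_i,u)$ is anti-invariant.

\begin{lem}\label{int}
For $p\nmid6N$, we have $r_p(\xi_0)\in H^1_f(F,V(1))$.
\end{lem}
\begin{proof}
At a place $v$ of potentially multiplicative reduction, $H^0(F_v,V)=0$ and there is no condition. At any other place, pass to an extension over which $E$ has a good model $\mathcal E$. It suffices to show that the boundary of $\xi_0$ in the special fibre vanishes. Then $\xi_0$ extends to $\mathcal E\times\mathcal E$, so its realization is unramified or crystalline \cite{Ni}.

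The boundary is a sum of terms $\ord_C(u)\,(\alpha_i,\beta_i)_*C$, where $C$ runs over the vertical components of a regular model of $X$. Suppose $v\nmid\ell$. Since $u^{\pm1}$ are integral over $\Z[1/\ell][j]$, only components on which $j$ has a pole contribute. These lie in the open Tate discs around the cusps. A map from an open disc to $\mathcal E$ has constant reduction, so they are contracted. At $\ell$ the reduction of $E$ is ordinary. The boundary is then an anti-invariant element of $\End(E/\F_{\ell^2})\otimes\Q$, on which $\Gal(\F_{\ell^2}/\F_\ell)$ acts trivially. So it is zero.
\end{proof}

\subsection{The archimedean place}
Let $m(r)=\int g(\rho)e^{2ir\rho}d\rho$, with $g\in C_c^\infty(\R)$ even. We let $m$ act through the Hodge Laplacian $\Box$, writing $\Box=\frac14+r^2$ on $(1,0)$-forms on $X^\circ(\C)$ and $\Box=1+4r^2$ on $1$-forms on $Y(U')$. On each half-plane, the kernel of $m$ has the form
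$$k(z,z')=-\pi^{-1}(z-\bar z')^{-2}(1+v)^2\Phi(v),\qquad v=\sinh^2\tfrac12d(z,z'),$$
with $\Phi$ smooth and compactly supported. Put $\psi(w)=\pi^{-1}\int_\R\Phi(w^2+y^2)\,dy$.

\begin{lem}\label{abel}
The operator $m$ sends the current of a cooriented plane in $\HH^3$ to $\psi(w)\,dw$.
\end{lem}
\begin{proof}
Apply $k(i,\cdot)$ to the eigenform $(\im z')^{ir-1/2}dz'$ and substitute $z'=2e^\rho y+ie^{2\rho}$. With $w=\sinh\rho$, this gives
$$g(\rho)=\pi^{-1}\int(1+w^2-y^2)\Phi(w^2+y^2)\,dy,\quad\text{hence}\quad\frac{dg}{dw}=(1+w^2)\psi'+3w\psi.$$
The current of the plane is $d(\frac12\sgn\rho)$. On functions of $\rho$, multiplication by $\cosh\rho$ turns $\Box-1$ into $-\partial_\rho^2$. So the image of the current is $da$, where $a\cosh\rho=g*(\frac12\cosh\rho\,\sgn\rho)$. Applying $\partial_\rho^2-1$ gives $(a'\cosh^2\rho)'=g'\cosh\rho$. By the formula above, the unique compactly supported solution is $a'=\psi(\sinh\rho)\cosh\rho$.
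\end{proof}

\begin{pro}\label{arch}
$\Reg\xi_0=\pm\langle z_1,hz_2\rangle$.
\end{pro}
\begin{proof}
For any $h'\in\cH$, let $I(m,h')$ be the integral of $\log|u|$ against the diagonal of the kernel of $m\circ h'\varphi$:
$$I(m,h')=\int_{X^\circ(\C)}\log|u(z,g)|\sum_{\gamma\in G(\Q),\ \det\gamma>0}(h'\varphi)(g^{-1}\gamma g)\,k(z,\gamma z)\overline{\gamma'(z)}\,dx\,dy.$$
Finitely many conjugacy classes $\gamma_\tau$ contribute. For each of them $K_\tau$ is a field, so the integrand has compact support modulo $Z_\tau(\Q)$, and $Z_\tau(\Q)$ acts simply transitively on $B(\Q)\backslash G(\Q)$. We insert \eqref{klf}, unfold for $s>1$ as in \cite{Za}, and let $s\to1$. We get
$$I(m,h')=\sum_\tau O(\tau,h')I_\tau,\qquad I_\tau=\int_{\C-\R}y\,k(z,\gamma_\tau z)\overline{\gamma_\tau'(z)}\,dx\,dy.$$
Put $x_1+iy_1=\sqrt\tau\,(z-\frac12)$ and $\kappa=(x_1^2+y_1^2-e)/2y_1$. Then $v=\kappa^2+e$ and
$$k(z,\gamma_\tau z)\overline{\gamma_\tau'(z)}=-\frac{(\kappa-i\sqrt\tau/2)^2}{4\pi y^2}\,\Phi(\kappa^2+e).$$
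The part even in $\kappa$ cancels between the two half-planes, so
$$I_\tau=\frac i{2\pi}\int_{y_1>0}\kappa\,\Phi(\kappa^2+e)\frac{dx_1\,dy_1}{y_1}.$$
For fixed $\kappa$, the point $(x_1,y_1-\kappa)$ moves on the circle of radius $\sqrt{\kappa^2+e}$ about the origin. If $\theta$ is its polar angle, then $dx_1dy_1/y_1=d\kappa\,d\theta$. Pairing $\kappa$ with $-\kappa$ leaves the part of the circle where $x_1^2>e$. Hence $I_\tau=\frac i2\int_{w^2>e}\psi$. By Proposition \ref{match} and Lemmas \ref{flux} and \ref{abel},
\begin{equation}\label{trace}
I(m,h')=\tfrac i2\,\langle\Sigma_1,\,m\,h'\Sigma_2\rangle,
\end{equation}
where the surfaces are viewed as currents.

We remove the continuous spectrum of $X^\circ$ as in \cite{LV}. Take a split prime $l\notin S$, congruent to $1$ modulo a sufficiently divisible integer. Then $\aleph=T_l-2\sqrt l\cos(r\log l)$ kills all Eisenstein series of level $U$. Apply \eqref{trace}, by linearity, to $m_0^2\,m\,\aleph\,h$, where $m_0$ is fixed and real with $m_0(i/2)=1$. The left side becomes a sum over cuspidal eigenforms. It converges absolutely, because the integral of $|\log|u||$ against the square of a normalized cusp form grows at most polynomially in the eigenvalue. On the right side, the $m_0\Sigma_i$ are smooth compactly supported forms.

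So both sides are integrals of $m$ against finite measures in the variable $\frac14+r^2\in[0,\infty)$. By Stone--Weierstrass these measures coincide. We compare their masses at $0$ and cancel $a_l-l-1\neq0$. For an orthonormal basis $(e_j)$ of $H^0(X_\C,\Omega^1)$, we obtain
$$\sum_j\langle\log|u|\,\Gamma^*e_j,e_j\rangle=\tfrac i2\langle z_1,hz_2\rangle.$$
By \eqref{seesaw}, the left side is $\pm\frac i{2n\Omega}\sum_i\int\log|u|\,\alpha_i^*\omega\wedge\overline{\beta_i^*\omega}$. Now take imaginary parts and use \eqref{reg}.
\end{proof}

\subsection{Reduction modulo $\q$}
In this subsection, all signs $\pm$ are independent of $\q$ and $\tau$.

\begin{pro}\label{modq}
$\red r_p(\xi_0)=\pm b(z_1,hz_2)$.
\end{pro}
\begin{proof}
We use Proposition \ref{match} for $hT_\q$. The $\tau\in(0,4)$ that occur on either side have odd valuation $\ge-1$ at $q$. Apart from $q$, their denominators are bounded. So $\ord_q\tau=-1$ when $q$ is large. Let $\mu=\mu_\tau$ be the root of $\mu+\mu^{-1}=\tau-2$ with $\im\mu>0$. Then $L_\tau=F(\mu)=FK_\tau$ is a quartic CM field in which $\q$ splits. Let $\mathfrak Q_\tau$ be the prime above $\q$ at which $\mu$ has valuation $1$.

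\emph{The Bianchi side.} The element $b_\q(\Sigma_1,h\Sigma_2)$ is the holonomy of $\mathfrak S_\q$ along the $1$-cycle $p_1^{-1}\Sigma_1\cap p_2^{-1}h\Sigma_2$, which projects to $\Sigma_1\cap hT_\q\Sigma_2$. Let $C$ be a component, coming from $P\cap g^{-1}P$, and let $s=s(g)$. This element commutes with $Z'_\tau$. Order its two eigenlines so that its ratio of eigenvalues is $\mu$. The geodesic $C$ corresponds to some $t\in Z'_\tau(\Q)$, whose ratio of eigenvalues is a unit $\varepsilon_C\in L_\tau$. Choose $t$ with $|\varepsilon_C|>1$, so that $\mathrm{length}(C)=\log|\varepsilon_C|$.

The isometry $s$ is the product of the reflections in the two planes, a rotation by twice the angle between the normals. The condition $\im\mu>0$ fixes the sign of the sine of this doubled angle about the direction of $t$. The intersection orientation is given by the sign of the sine of the angle itself. It therefore differs from the direction of $t$ by $\pm\sgn(n_1,n_2)=\pm\sgn\tr s$.

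In the tree of $F_\q$, the level structure along $C$ is an oriented edge $(y,s^{-1}y)$. Since $\ord_q\tau=-1$, the element $s$ translates the apartment of $Z'_\tau$ by one step. So the edge lies in that apartment, and its direction is determined by the valuation of $\mu$. The holonomy of $t$ is thus $\varepsilon_C^{\pm1}$ modulo $\mathfrak Q_\tau$. Putting $\varepsilon_\tau=\prod_C\varepsilon_C^{n(C)}$ and using \eqref{length}, we find
\begin{equation}\label{top}
b_\q(\Sigma_1,h\Sigma_2)=\prod_\tau(\varepsilon_\tau\bmod\mathfrak Q_\tau)^{\pm1},\qquad\log|\varepsilon_\tau|=|\delta|^{1/2}O'(\tau,hT_\q).
\end{equation}

\emph{Comparison of units.} The correspondence $\Gamma T_q$ meets the diagonal only in CM points, in the divisor $\sum_\tau(D_{\mu_\tau}+D_{1/\mu_\tau})$. Here $D_\mu$ collects the branches of slope $\mu$, so it is defined over $\Q(\mu)$. Hence $\varepsilon'_\tau=u(D_\mu)/u(D_{1/\mu})$ lies in $L_\tau$. The fixed points of $\gamma_\tau$ have imaginary parts $\pm|\delta|^{1/2}/2$. Unfolding \eqref{klf} over $Z_\tau(\Q)$ gives
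$$\log|\varepsilon'_\tau|=\pm|\delta|^{1/2}O(\tau,hT_\q).$$
Since CM points are integral, $\varepsilon'_\tau$ is a unit outside $\ell$. It is inverted by $\Gal(L_\tau/K_\tau)$, and the prime of $K_\tau$ above $\ell$ is inert in $L_\tau$. So it is a unit. A unit of a quartic CM field with absolute value $1$ at one complex place is a root of unity. Proposition \ref{match} therefore gives
\begin{equation}\label{units}
\varepsilon'_\tau=\varepsilon_\tau^{\pm1}\quad\text{up to a $24$th root of unity.}
\end{equation}

\emph{The modular side.} Modulo $\q$ we have $\Gamma T_q=\Gamma'+\Gamma''$, with $\Gamma'=(\Fr\times1)^*\Gamma$ and $\Gamma''=(1\times\Fr)^*\Gamma$. On each Hecke curve occurring in $\Gamma T_q$, the diagonal cuts out a Cartier divisor over $\Z_q$ that avoids the cusps and has no vertical component. So the intersection cycle specializes. Its points have ordinary reduction, because $q$ splits in $K_\tau$. A branch specializes into $\Gamma'$ or $\Gamma''$ according as its slope reduces to $0$ or $\infty$. Hence
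\begin{equation}\label{frob}
u(\Gamma'\cdot\mathrm{diag})/u(\Gamma''\cdot\mathrm{diag})=\prod_\tau(\varepsilon'_\tau\bmod\mathfrak Q_\tau).
\end{equation}

It remains to compare the left side with \eqref{red}. By \eqref{seesaw}, $\cO(n\Gamma')$ is the product of the bundles $(\Fr\alpha_i\times\beta_i)^*\cP$. It inherits a trivialization along the union of the curves $\{c\}\times X$ and $X\times\{c\}$, where $c$ runs over the cusps. Let $\sigma$ be the canonical rational section divided by this trivialization. As $\Gamma$ and its transpose kill cuspidal divisors, $\sigma$ is constant on each irreducible component of this union.

In Tate parameters $t,t'$ at a pair of cusps, the canonical section is a unit times a product of powers of binomials $t'^a-\zeta t^b$. The roots of unity $\zeta$ have order bounded independently of $q$. So the constants on two components that meet differ by a root of unity of bounded order. The same is then true of the values $\sigma(c,c)$, for the cusps $c$ of one geometric component of $X$. Now $\mathrm{div}\,u$ has degree zero on each such component. By Weil reciprocity, normalizing the section at the cusps changes $u(n\Gamma'\cdot\mathrm{diag})$ only by a root of unity of bounded order.

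The same argument applies to $\Gamma''$, and $(1\times\Fr)^*\cP=(\Ver\times1)^*\cP$. So \eqref{frob} represents $\pm\red r_p(\xi_0)$ in $\mathcal U_p$. We conclude by \eqref{top}, \eqref{units} and the equality $b(\Sigma_1,h\Sigma_2)=b(h_0\Sigma_1,h_0\Sigma_2)=b(z_1,hz_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rec}]
Since $\Pi$ is irreducible, $z_i=t_i\x$ for rational combinations $t_i$ of Hecke correspondences at $S$. The transpose $t_2^*$ is adjoint to $t_2$ for both $\langle\ ,\ \rangle$ and $b$. By uniqueness of the new vector, $h\,t_2^*t_1\x=c\,\x$ with $c\in\Q$. So $\langle z_1,hz_2\rangle=c\langle\x,\x\rangle$ and $b(z_1,hz_2)=c\,b(\x,\x)$, and $c\ne0$ by Lemma \ref{test}. Take $\xi=\xi_0/c$, and apply Lemma \ref{int} and Propositions \ref{arch} and \ref{modq}.
\end{proof}

\section{Calegari--Geraghty theory and the index of $\xi$}

From now on $p$ is admissible and $\m=(p,\,T_v-a_v:v\nmid N)$. A Taylor--Wiles set $Q$ is a finite set of primes $\q$, with distinct norms $q\equiv1\pmod p$, at which Frobenius has distinct eigenvalues $\alpha_\q^{\pm1}\in\F_p$ on $E[p]$. Let $Y_1(Q)\to Y_0(Q)$ be the covering defined by the classes $\mathfrak S_\q$, with group $\Delta_Q=\prod_{\q\in Q}\F_q^\times\otimes\Z_p$. Define $\m_Q$ by replacing $T_\q-a_\q$ with $U_\q-\alpha_\q$. Put $M_Q=H^2(Y_1(Q),\Z_p)_{\m_Q}$, and let $\TT_Q\subset\End M_Q$ be generated by the $T_v$ outside a large finite set. These ideals are non-Eisenstein. So the localized boundary cohomology vanishes, and the localized cohomology modulo $p$ lies in degrees $1$ and $2$.

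\subsection{Local-global compatibility}

\begin{pro}\label{lgc}
There is a lifting $\rho_Q\colon G_F\to\GL_2(\TT_Q)$ of $E[p]$, with cyclotomic determinant and Frobenius traces $T_v$, which is unramified outside $pNDQ$ and flat above $p$. For $\q\in Q$, inertia at $\q$ acts by the diamond character and its inverse.
\end{pro}
\begin{proof}
As $p$ splits in $F$, the representation exists without a nilpotent ideal by \cite{CGH}. We make the level neat at an auxiliary prime, with index prime to $p$. Varying that prime shows that $\rho_Q$ is unramified there. It remains to study the places $\p,\bar\p$ above $p$ and the places $\q,\bar\q$ for $\q\in Q$. We may replace $\TT_Q$ by its image in $\End(M_Q/p^m)$, and then by any finite ring containing that image.

\emph{Change of weight.} We use the conventions of \cite{ACC}, and write $\varepsilon$ for the cyclotomic character. Let $X_K$ be the space for $\GL_{2/F}$ obtained by adding Iwahori level at $\p,\bar\p$ and the $\bar\q$. Stabilization at one of these places, followed by a degeneracy map, is multiplication by $\alpha-\alpha^{-1}$, where $\alpha$ is the chosen root of the Hecke polynomial. This is a unit, so $M_Q$ is a direct factor of $H^2(X_K,\Z_p)^{\rm ord}$.

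Put $k=(p-1)p^m$, $\lambda_\p=(3k,k)$ and $\lambda_{\bar\p}=(0,-7k)$. By Hida's independence of weight and the vanishing of the localized $H^3$, the module $M_Q/p^m$ is a subquotient of $H^2(X_K,V_\lambda)^{\rm ord}$. We twist by a character $\nu$ of order prime to $p$, ramified at one more auxiliary prime, such that $\nu(\q\bar\q)\not\equiv1,\alpha_\q^{\pm2}$ for $\q\in Q$. Put $\rho_1=\rho_Q^\vee\otimes\nu$ and $\rho_2=\rho_1^{c\vee}\varepsilon^{-3}$. The four Frobenius eigenvalues of $\bar\rho_1\oplus\bar\rho_2$ at $\q$ are then distinct.

\emph{Passage to $U(2,2)$.} The weight $\lambda$ corresponds to $(7k,0,3k,k)=w\cdot\tilde\lambda$, where $\tilde\lambda=(7k,3k-1,k-1,2)$ and $w$ is a Kostant representative of length $2$. Let $\tilde X$ be the space for $U(2,2)$ at the corresponding level $\tilde K$, and $\tilde\m$ the ideal attached to $\bar\rho_1\oplus\bar\rho_2$. By \cite[Theorem 5.4.3]{ACC}, the Satake transform maps the ordinary Hecke algebra of $H^4(\partial\tilde X,V_{\tilde\lambda})_{\tilde\m}$ to that of the localized $H^2(X_K,V_\lambda)$.

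The proof of that theorem is functorial in the representation of the Levi subgroup at $p$. It therefore applies to any operators away from $p$ that are compatible with restriction to the identity coset of the Siegel stratum. This holds for $[\tilde Kt\tilde K]$ with $t\in\GL_4(\Q_q)$ diagonal and contracting. Indeed, its coset representatives can be taken upper triangular, so it restricts to a power of $q$ times $[KtK]$. We include these operators.

The representation $\bar\rho_1\oplus\bar\rho_2$ is decomposed generic: take a prime $l\equiv-1\pmod p$, split in the field cut out by $\nu$, with $a_l\not\equiv0$. By \cite{CS}, extended to imaginary quadratic fields in \cite{Ko}, the module $H^4(\tilde X,V_{\tilde\lambda})_{\tilde\m}$ is torsion free and surjects onto the boundary cohomology. However one splits $\{7k+3,3k+1,k,2\}$ into two pairs, the two differences are unequal. So no cusp form on the Levi subgroup contributes to the boundary, and this module is rationally cuspidal \cite[\S2.4]{ACC}. No nilpotent ideal has appeared, because $4$ is already the middle degree.

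\emph{Conclusion.} Local-global compatibility for cusp forms on $U(2,2)$ gives identities in the Hecke algebra of the ordinary part of this module \cite[\S\S2.2, 2.3, 5.4]{ACC}. Their images are identities for $t=\tr\rho_1+\tr\rho_2$:
$$t\Big(g\prod_{i=1}^4\big(g_i-\chi_i(g_i)\big)\Big)=0\quad(g\in G_F,\ g_i\in G_{F_\p}),\qquad t|_{W_{F_\q}}=\psi_1+\dots+\psi_4.$$
On inertia, the characters $\chi_i$ are $\varepsilon^{-2},\varepsilon^{-k},\varepsilon^{-3k-1},\varepsilon^{-7k-3}$. Modulo $p^m$ these are $\varepsilon^{-2},1,\varepsilon^{-1},\varepsilon^{-3}$. The $\psi_i$ are given by the operators at $q$. Two of them are unramified and lift the eigenvalues of $\bar\rho_2$. The other two lift those of $\bar\rho_1$, and restrict on inertia to the diamond character and its inverse.

The $\bar\rho_j$ are absolutely irreducible and not isomorphic, so the group algebra surjects onto $M_2\times M_2$. Hence each $\rho_j$ kills $\prod_i(g_i-\chi_i(g_i))$, and has a filtration with graded pieces of types $\chi_1,\dots,\chi_4$. The $\bar\chi_i$ are distinct, so exactly two pieces are nonzero, and they are free of rank one. Thus $\rho_1$ has the subcharacter $\chi_2$, and $\rho_2$ has the subcharacter $\chi_1$. This says that $\rho_Q$ is ordinary of weight two at $\p$ and $\bar\p$. As $a_p^2\not\equiv1$, it is flat \cite[\S2.4]{DDT}.

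At $\q$, each $\rho_j$ is a sum of two characters by the Taylor--Wiles lemma. These four characters are residually distinct and have sum $\sum\psi_i$, so they are the $\psi_i$. For $j=1$ this gives the assertion at $\q$. For $j=2$ it shows that $\rho_Q$ is unramified at $\bar\q$.
\end{proof}

\subsection{Patching}
Let $R_Q$ be the ring of deformations of $E[p]|_{G_F}$ with cyclotomic determinant, flat above $p$ and unramified outside $pNDQ$. Put $R=R_\emptyset$ and $M=M_\emptyset$. By $(Loc)$, the local problems at $v\mid ND$ are unobstructed, and $H^1(F_v,W)=H^1_f(F_v,W)$. Hence the cotangent module of $R$ at the point $R\to\Z_p$ given by $E$ is the Pontryagin dual of $\Sel(F,W)$.

Let $r$ be the dimension of the tangent space of $R/p$. By the Greenberg--Wiles formula, the dual Selmer group in $H^1(F,(T/p)(1))$ has dimension $r+1$. By $(Surj)$, for every $n$ there is a Taylor--Wiles set $Q_n=\{\q_{0,n},\dots,\q_{r,n}\}$, with norms $\equiv1\pmod{p^n}$, such that the dual Selmer group injects into the sum of its localizations at $Q_n$ \cite[\S2.8]{DDT}. Then $R_{Q_n}$ is a quotient of $R_\infty=\Z_p[[t_1,\dots,t_r]]$, and we arrange that $E$ corresponds to $\mathfrak a=(t_1,\dots,t_r)$. Let $S_\infty=\Z_p[[y_0,\dots,y_r]]$ map onto $\Z_p[\Delta_{Q_n}]$, with $1+y_i$ generating the $i$-th factor.

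The localized cohomology of $Y_1(Q_n)$ is computed by a minimal complex $C_n$ of two free $\Z_p[\Delta_{Q_n}]$-modules of equal rank, in degrees $1$ and $2$. Pull-back and localization identify $C_n/(y)$ with the complex $C$ for $Y$ \cite{CG,KT}. Represent the $t_j$ by Hecke operators, acting on $C_n$ by chain maps. After passing to a subsequence, the differentials, these chain maps and the ring homomorphisms converge. As in \cite{CG}, we obtain a complex $C_\infty$ of free $S_\infty$-modules with $C_\infty/(y)=C$, and an action of $R_\infty$ on $M_\infty=H^2(C_\infty)$. By Proposition \ref{lgc}, $S_\infty$ acts on $M_\infty$ through a map $S_\infty\to R_\infty$ that sends the $y_i$ into $\mathfrak a$, and $R$ is a quotient of $R_\infty/(y)$.

Since $\dim R_\infty=\dim S_\infty-1$, the differential of $C_\infty$ is injective. So $M_\infty$ has depth $\dim R_\infty$ and is free over $R_\infty$. It follows that $R=R_\infty/(y)$ and that $M$ is free over $R$. The generalized $\Pi$-eigenspace of $M[1/p]$ is a line. Hence $M_\infty$ has rank one and $R_{\mathfrak a}=\Q_p$. Write $y_i=\sum_jm_{ij}t_j$ in $R_\infty$, and let $\mu_0,\dots,\mu_r$ be the signed maximal minors of $(m_{ij})$. Modulo $\mathfrak a$, this matrix presents the cotangent module. Therefore $\Sel(F,W)$ is finite and
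\begin{equation}\label{fitt}
(\mu_0(0),\dots,\mu_r(0))=\#\Sel(F,W)\cdot\Z_p.
\end{equation}
Moreover, $H^1(Y,\Z_p)_\m=\mathrm{Tor}_1^{S_\infty}(M_\infty,\Z_p)$ is the Koszul homology $H_1(y;R_\infty)$. This identification respects the $t_j$, since chain maps of the resolution $C_\infty$ are determined up to homotopy by their effect on $M_\infty$. By Poincar\'e duality $H^1(Y,\Z_p)_\m=\Hom(M,\Z_p)$, so its $\mathfrak a$-torsion is $\Z_p\x$.

\begin{lem}\label{kos}
The $\mathfrak a$-torsion of $H_1(y;R_\infty)$ is generated by the cycle $(\mu_0,\dots,\mu_r)$.
\end{lem}
\begin{proof}
The ideals $(y)$ and $(t)$ both have grade $r$. So the Koszul cochain complexes $K(y)$ and $K(t)$ have no cohomology below degree $r$. For either of them, $H^r\mathrm{RHom}_{R_\infty}(\Z_p,K)=H^r(K)[\mathfrak a]$. We have $\mathrm{RHom}(\Z_p,R_\infty)=\Z_p[-r]$, and the differentials have entries in $\mathfrak a$. So the projection from $K$ to its term $R_\infty$ in degree zero induces an isomorphism on $H^r\mathrm{RHom}(\Z_p,-)$.

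The exterior powers of $(m_{ij})$ give a map $K(t)\to K(y)$ compatible with these projections. It therefore identifies $H^r(K(t))=\Z_p$ with $H^r(K(y))[\mathfrak a]=H_1(y;R_\infty)[\mathfrak a]$. In degree $r$ it is given by the minors.
\end{proof}

\subsection{Proof of Theorem \ref{index}}
Let $\beta_i\colon H^1(C)\to H^2(C)=M$ be the connecting map of $C_\infty$ for the quotient $\Z_p[y_i]/(y_i^2)$ of $S_\infty$. Up to sign, it sends a Koszul cycle to its $i$-th coordinate in $R\cong M$. Cup product with $\x$ is a surjection $M\to\Z_p$ that kills $\mathfrak aM$. By Lemma \ref{kos},
\begin{equation}\label{bock}
\x\cup\beta_i\x\in\mu_i(0)\,\Z_p^\times.
\end{equation}

Fix $m$, and let $n$ be large in our subsequence. Modulo $p^m$, the map $\beta_i$ is the connecting map of $C_n$. This is cup product with $\log\mathfrak S_\q$ on $Y_0(Q_n)$, where $\q=\q_{i,n}$ and $\log\colon\F_q^\times\to\Z/p^m$ is surjective. The cup product commutes with stabilization at the other primes of $Q_n$, so we may compute on $Y_0(\q)$.

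There $\x$ becomes a unit multiple of $p_1^*\x-\alpha^{-1}p_2^*\x$, where $\alpha\in\Z_p$ is the Frobenius eigenvalue lifting $\alpha_\q$. The linear form on $M$ becomes a unit multiple of cup product with the Atkin--Lehner transform $p_2^*\x-\alpha^{-1}p_1^*\x$, which is a primitive vector on the dual eigenline. Classes of degree one anticommute, so
\begin{equation}\label{dh}
\x\cup\beta_i\x\equiv\text{unit}\cdot(1-\alpha^{-2})\log b_\q(\x,\x)\pmod{p^m}.
\end{equation}
The factor $1-\alpha^{-2}$ is a unit.

As $\Sel(F,W)$ is finite, Poitou--Tate duality shows that $H^1_f(F,T(1))$ has rank one. It is torsion free by $(Surj)$. Let $c$ be a generator, and write $r_p(\xi)=\lambda c$ with $\lambda\in\Q_p$. The reduction of $c$ is a nonzero element of the dual Selmer group, so it is locally nonzero at some $\q\in Q_n$. At such a prime, $\Fr-\Ver$ generates the Frobenius invariants of $T/p$. Hence $\log\red_\q c$ is a unit for some $\q\in Q_n$.

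By Theorem \ref{rec} there is an integer $a\geq0$, independent of $m$ and $n$, such that $p^a\lambda\in\Z_p$ and
$$p^a\lambda\log\red_\q c\equiv\pm p^a\log b_\q(\x,\x)\pmod{p^m}\qquad(\q\in Q_n).$$
Take $m$ large and compare the ideals generated by the two sides as $\q$ varies in $Q_n$. By \eqref{fitt}, \eqref{bock} and \eqref{dh}, we get $\lambda\Z_p=\#\Sel(F,W)\cdot\Z_p$. \qed

\section{The Bloch--Kato conjecture}

\subsection{The period relation}
Let $\mathfrak d$ be the different of $F$, and $a(\cdot)$ the coefficients of $L(E/F,s)$. Let $\omega_\Pi$ be the harmonic newform whose $dt$-component on the identity component of $Y$ is
$$\pi^2\sum_{\alpha\in F^\times}a(\alpha\mathfrak d)\,tK_0(4\pi|\alpha|t)\,e^{2\pi i\tr(\alpha z)}\,dt.$$
Define $\Omega_\Pi$ by $[\omega_\Pi]=\Omega_\Pi\,\x$. The Rankin--Selberg method \cite{Ur,Hi} gives
\begin{equation}\label{norm}
\langle\omega_\Pi,\omega_\Pi\rangle\sim L(A/F,1)/\pi.
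\end{equation}
Indeed, the archimedean integral is $\pi^4(4\pi)^{-4}\int_0^\infty t^3(K_0^2+K_1^2)\,dt=2^{-8}$. The Dirichlet series is $\zeta_F(s)L(A/F,s)/\zeta_F(2s)$, and the Eisenstein series has residue $\sim\pi\,\mathrm{Res}_{s=1}\zeta_F/\zeta_F(2)$. The factors at $N$ are units by $(Loc)$. Theorem \ref{per} thus follows from the next statement.

\begin{pro}
$\Omega_\Pi\sim\Omega$.
\end{pro}
\begin{proof}
By Birch's lemma, for a finite order character $\nu$ of $F$ of conductor prime to $Np$, the value $L(E/F,\nu,1)$ is a $p$-integral combination of integrals of $\omega_\Pi$ between cusps. Since $\m$ is non-Eisenstein, $\x$ lifts to $H^1_c(Y,\Z_p)$. So $L(E/F,\nu,1)/\Omega_\Pi$ is algebraic and $p$-integral.

\emph{Step 1: $\Omega_\Pi/\Omega$ is algebraic, of valuation $\le0$.} It suffices to find characters $\nu$ for which $L(E/F,\nu,1)/\Omega$ is algebraic of arbitrarily small valuation. Put $E_1=E$ and $E_2=E^\chi$. The product of their real periods is $\sim\Omega$. For squarefree $d$ prime to $NDp$, let $\theta_{i,d}$ be the Mazur--Tate element of $E_i$ in the $\Z_p$-group ring of $(\Z/d)^\times\otimes\Z_p$. The \emph{order} of an element of this ring will mean the order of its reduction modulo $p$ in the augmentation filtration.

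The curves $E_i$ are ordinary and non-anomalous at $p$, with surjective residual representation. Their Tamagawa numbers are prime to $p$ by $(Loc)$. Their Iwasawa main conjecture is known \cite{Ka,SU,BCS}. Under these conditions, Sakamoto \cite{Sa} shows that the Kurihara numbers come from a basis of the module of Kolyvagin systems of rank zero, with the following consequence. Let $d$ be a product of primes $q\equiv1\pmod p$ with $E_i(\F_q)/p\cong\F_p$, such that $\Sel(\Q,E_i[p])\to\bigoplus_{q\mid d}E_i(\F_q)/p$ is an isomorphism. Then the Selmer group with transverse conditions at $d$ vanishes, so the Kurihara number of $d$ is nonzero. This number is the coefficient of $\prod_{q\mid d}(\gamma_q-1)$ in $\theta_{i,d}$ modulo $p$, where the $\gamma_q$ generate the cyclic factors. Thus $\theta_{i,d}$ has order at most $r_i=\dim\Sel(\Q,E_i[p])$.

For $j$ large, use Chebotarev's theorem to choose such integers $d_1,d_2$ with all prime factors $\equiv1\pmod{p^j}$. Choose a further prime $q_0\equiv1\pmod{p^j}$, with $a_{q_0}\not\equiv\pm2\pmod p$, modulo which no prime factor of $d_1d_2$ is a $p$-th power. Let $d=q_0\,\mathrm{lcm}(d_1,d_2)$. Removing a prime $q$ from the modulus multiplies the Mazur--Tate element by $a_q(E_i)-\sigma_q-\sigma_q^{-1}$. This factor is a unit for $q=q_0$. For the other $q\mid d$ it has order at most $2$, as long as $q_0$ divides the modulus. Orders add in the range below $p^j$. Hence $\theta_{1,d}\theta_{2,d}$ has order at most $3(r_1+r_2)$, in at most $r_1+r_2+1$ variables $\gamma_q-1$.

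Along a subsequence of $j$, these elements converge modulo $p$ to a nonzero power series over $\F_p$. This series remains nonzero when its variables are replaced by $t^{p^{k_1}},t^{p^{k_2}},\dots$, for fixed rapidly increasing $k_1,k_2,\dots$. Let $\nu_j$ send the generators $\gamma_q$ to $\zeta^{p^{k_1}},\zeta^{p^{k_2}},\dots$, where $\zeta$ has order $p^j$. For large $j$, the character $\nu_j$ is primitive, and the valuation of $\nu_j(\theta_{1,d}\theta_{2,d})$ is $O(p^{-j})$. This value is $\sim L(E/F,\nu_j^{-1}\circ\Nm,1)/\Omega$, as required.

\emph{Step 2: $L(E/F,\nu,1)/\Omega$ is $p$-integral if $\nu$ has conductor $\mathfrak c$ prime to $NDp$.} Let $f$ be the newform of $E$, and $\theta_\nu$ the theta series of weight one. By Rankin's method \cite{Sh},
$$L(E/F,\nu,1)=2\pi^2\int_{X_0(N)}g\,\bar f\,dx\,dy.$$
Here $g$ is the trace from level $ND\Nm\mathfrak c$ of the product of $\theta_\nu$ with a $p$-integral Eisenstein series of weight one. The level is prime to $p$, so $g$ is $p$-integral. As $E[p]$ is irreducible, we may make $g$ cuspidal by a Hecke operator acting on $f$ as a unit. We may also choose a parametrization $X_0(N)\to E$ with Manin constant prime to $p$. The push-forward of $2\pi i\,g\,dz$ is a $p$-integral multiple of $\omega$. The projection formula gives the claim.

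\emph{Step 3: $\Omega_\Pi/\Omega$ has valuation $\ge0$.} The $\Z_p$-homology in degree one of the identity component is generated by matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(N)\subset\SL_2(\cO_F)$, with periods $\int_0^{b/d}\omega_\Pi$. Multiplication by unipotent matrices does not change the period. So we may first make $b$ prime to $p$, and then make $d$ a prime element not dividing $D$ with $d\equiv2\pmod p$. The ray class group modulo $d$ then has order prime to $p$. By Fourier inversion on this group, the period is a $p$-integral combination of values $L(E/F,\nu,1)$ with $\mathfrak c\mid d$. By Step 2, $(\Omega_\Pi/\Omega)\,\x$ is $p$-integral on the identity component.

Finally, $\x$ is nonzero modulo $p$ on that component. Indeed, by $(Surj)$, every other component is reached from it by some $T_{\mathfrak l}$ with $a_{\mathfrak l}\not\equiv0\pmod p$.
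\end{proof}

\subsection{The Tamagawa number}\label{tam}
We first write out the conjecture for $A(1)$ over $F$. Put $c=\xi/\ind_p\xi$, so that $r_p(c)$ generates $H^1_f(F,T(1))$. Let $A_B=\End^0H_1(E(\C),\Z)$, and let $\mathfrak t=A_{dR}/\mathrm{Fil}^1$ carry its natural integral structure at $p$. The $p$-part of \cite[Conjecture 5.15]{BK} reads
\begin{equation}\label{bk}
L(A/F,1)\sim\#\Sha\cdot\vol\big(\mathfrak t_\C/(2\pi iA_B+\Z c)\big),
\end{equation}
because the remaining factors are trivial. The global $H^0$ terms vanish by $(Surj)$. At $v\mid ND$, the assumption $(Loc)$ makes the Euler factor a unit and gives $H^1_f(F_v,T(1))=0$. Above $p$ the weights lie in the Fontaine--Laffaille range, so \cite[Theorem 4.1]{BK} applies. By Flach's duality \cite{Fla}, the $p$-part of $\Sha$ is dual to the finite group $\Sel(F,W)$; compare \cite{TU2}.

To compute the volume, identify $H_1(E(\C),\R)$ with $\C$ by means of $\omega$. An element of $A_B\otimes\R$ is a map $z\mapsto iaz+b\bar z$, with $a\in\R$ and $b\in\C$. The covolume of $A_B$ in these coordinates is a power of $2$. In integral bases of the two graded pieces of $\mathfrak t$, such an element has coordinates $\pm ia$ and $\pm b\,\Omega/\pi$. So $2\pi iA_B$ has covolume $\sim\pi^3(\Omega/\pi)^2$ in its real span, and $c$ contributes $\Reg c$ in the remaining direction $\R J$. Thus \eqref{bk} is equivalent to
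$$L(A/F,1)\sim\pi\,\Omega^2\,\#\Sel(F,W)\cdot\Reg\xi/\ind_p\xi,$$
which is the first formula of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is contained in Theorem \ref{index}. By Theorems \ref{rec} and \ref{per}, we have $\Reg\xi\sim L(A/F,1)/\pi\Omega^2$. By Theorem \ref{index}, $\ind_p\xi=\#\Sel(F,W)$. This proves the first formula.

The conjecture for $A(1)$ over $\Q$ states that $L(A,1)\sim\pi\,\Omega\,\#\Sel(\Q,W)$, and it holds at $p$ by \cite{DFG}. We have $\Sel(F,W)=\Sel(\Q,W)\oplus\Sel(\Q,W\otimes\chi)$. Dividing gives the second formula. Since the conjecture is compatible with direct sums and $\xi$ is anti-invariant, this is the conjecture for $A\otimes\chi(1)$.
\end{proof}

\begin{thebibliography}{AHTW}\small
\bibitem[AC]{AC} L. A'Campo, \emph{Rigidity of automorphic Galois representations over CM fields}, IMRN (2024).
\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763, and the companion paper cited there.
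\bibitem[ACC+]{ACC} P. Allen et al., \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem[Be]{Be} A. Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985).
\bibitem[BSV]{BSV} N. Bergeron, M. H. \c Seng\"un, A. Venkatesh, \emph{Torsion homology growth and cycle complexity of arithmetic manifolds}, Duke Math. J. 165 (2016).
\bibitem[BK]{BK} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, Grothendieck Festschrift I (1990).
\bibitem[BCS]{BCS} A. Burungale, F. Castella, C. Skinner, \emph{Base change and Iwasawa main conjectures for $\GL_2$}, IMRN (2025).
\bibitem[CG]{CG} F. Calegari, D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem[CGH+]{CGH} A. Caraiani et al., \emph{Shimura varieties at level $\Gamma_1(p^\infty)$ and Galois representations}, Compos. Math. 156 (2020).
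\bibitem[CS]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).
\bibitem[DDT]{DDT} H. Darmon, F. Diamond, R. Taylor, \emph{Fermat's last theorem}, Current Developments in Mathematics (1995).
\bibitem[DHRV]{DHRV} H. Darmon, M. Harris, V. Rotger, A. Venkatesh, \emph{The derived Hecke algebra for dihedral weight one forms}, Michigan Math. J. 72 (2022).
\bibitem[DFG]{DFG} F. Diamond, M. Flach, L. Guo, \emph{The Tamagawa number conjecture of adjoint motives of modular forms}, Ann. Sci. ENS 37 (2004).
\bibitem[Fla]{Fla} M. Flach, \emph{A generalisation of the Cassels--Tate pairing}, J. reine angew. Math. 412 (1990).
\bibitem[Fli]{Fli} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. SMF 116 (1988).
\bibitem[FH]{FH} Y. Flicker, J. Hakim, \emph{Quaternionic distinguished representations}, Amer. J. Math. 116 (1994).
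\bibitem[GV]{GV} S. Galatius, A. Venkatesh, \emph{Derived Galois deformation rings}, Adv. Math. 327 (2018).
\bibitem[Ha1]{Ha1} J. Hakim, \emph{Distinguished $p$-adic representations}, Duke Math. J. 62 (1991).
\bibitem[Ha2]{Ha2} J. Hakim, \emph{Admissible distributions on $p$-adic symmetric spaces}, J. reine angew. Math. 455 (1994).
\bibitem[Hi]{Hi} H. Hida, \emph{Non-critical values of adjoint $L$-functions for $\SL(2)$}, Proc. Sympos. Pure Math. 66 (1999).
\bibitem[HZ]{HZ} F. Hirzebruch, D. Zagier, \emph{Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. 36 (1976).
\bibitem[IKMU]{IKMU} S. Iyengar, C. Khare, J. Manning, E. Urban, \emph{Congruence modules in higher codimension and zeta lines in Galois cohomology}, PNAS 121 (2024).
\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
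\bibitem[KT]{KT} C. Khare, J. Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).
\bibitem[Ki]{Ki} G. Kings, \emph{The Tamagawa number conjecture for CM elliptic curves}, Invent. Math. 143 (2001).
\bibitem[Ko]{Ko} T. Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.
\bibitem[LV]{LV} E. Lindenstrauss, A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, GAFA 17 (2007).
\bibitem[LZ]{LZ} D. Loeffler, S. Zerbes, \emph{Iwasawa theory for the symmetric square of a modular form}, J. reine angew. Math. 752 (2019).
\bibitem[Mo]{Mo} D. Molin, \emph{On derived Galois deformation rings in characteristic 0 and a conjecture of Venkatesh}, arXiv:2611.28988.
\bibitem[Ni]{Ni} W. Nizio\l, \emph{On the image of $p$-adic regulators}, Invent. Math. 127 (1997).
\bibitem[PV]{PV} K. Prasanna, A. Venkatesh, \emph{Automorphic cohomology, motivic cohomology, and the adjoint $L$-function}, Ast\'erisque 428 (2021).
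\bibitem[RR]{RR} C. Rader, S. Rallis, \emph{Spherical characters on $p$-adic symmetric spaces}, Amer. J. Math. 118 (1996).
\bibitem[Ra]{Ra} D. Ramakrishnan, \emph{A refinement of the strong multiplicity one theorem for $\GL(2)$}, Invent. Math. 116 (1994).
\bibitem[Sa]{Sa} R. Sakamoto, \emph{$p$-Selmer group and modular symbols}, Doc. Math. 27 (2022), arXiv:2106.03370.
\bibitem[Sh]{Sh} G. Shimura, \emph{The special values of the zeta functions associated with cusp forms}, Comm. Pure Appl. Math. 29 (1976).
\bibitem[SU]{SU} C. Skinner, E. Urban, \emph{The Iwasawa main conjectures for $\GL_2$}, Invent. Math. 195 (2014).
\bibitem[TU1]{TU1} J. Tilouine, E. Urban, \emph{Integral period relations and congruences}, arXiv:1811.11166.
\bibitem[TU2]{TU2} J. Tilouine, E. Urban, \emph{On the cohomology of $\GL(N)$ and adjoint Selmer groups}, arXiv, January 2021.
\bibitem[Ur]{Ur} E. Urban, \emph{Formes automorphes cuspidales pour $\GL_2$ sur un corps quadratique imaginaire. Valeurs sp\'eciales de fonctions $L$ et congruences}, Compos. Math. 99 (1995).
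\bibitem[Ve]{Ve} A. Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019).
\bibitem[Za]{Za} D. Zagier, \emph{Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields}, Lecture Notes in Math. 627 (1977).
\end{thebibliography}
\end{document}
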